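\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\OGn}{\mathrm{OG}(n,2n{+}1)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\bfdef}[1]{{\bf \emph{#1}}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}

\title[Reality and transversality by the maximum principle]
{Reality and transversality in $\OGn$ by the maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of Purbhoo's reality and
transversality theorem for $\OGn$, using the maximum principle for
subharmonic functions. The same argument proves the
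Mukhin-Tarasov-Varchenko theorem, and extends its reality statement to
curves of any genus.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Mukhin-Tarasov-Varchenko theorem}
\label{sec:MTV}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $1 \leq d \leq m$. Write $E = \CC_{m-1}[z]$ for the space of
polynomials of degree less than $m$, and $X = \Gr(d,E)$ for the
Grassmannian of its $d$-dimensional subspaces. Call $x \in X$
\bfdef{real} if it has a basis of polynomials with real coefficients.

For $p \in E$ and $a \in \CC$, let $\ord_a p$ be the order of vanishing
of $p$ at $z=-a$, and let $\ord_\infty p := m-1-\deg p$. (We identify
$-\infty$ with $\infty$, and give the zero polynomial infinite order.)
The \bfdef{osculating flag} $F_\bullet(a)$ at $a \in \CP^1$ consists of
the subspaces
$$F_i(a) := \{p \in E \mid \ord_a p \geq m-i\}\,.$$
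On the nonzero elements of $x \in X$, the function $\ord_a$ takes
exactly $d$ values $e_1 > \dots > e_d \geq 0$, the \bfdef{orders} of $x$
at $a$. A basis $f_1, \dots, f_d$ of $x$ is \bfdef{adapted} to $a$ if
$\ord_a f_i = e_i$ for all $i$. The \bfdef{weight} of $x$ at $a$ is
$$\wt_a(x) := e_1 + \dots + e_d - \tbinom{d}{2} \ \geq\ 0\,.$$
Finally, inside the tangent space $T_xX = \Hom(x,E/x)$, let $N_a(x)$ be
the subspace of maps that have a linear lift $\theta : x \to E$ with
$\ord_a \theta(p) \geq \ord_a p$ for all $p \in x$.

The following is a pointwise form of the theorem of Mukhin, Tarasov and
Varchenko~\cite{MTV1, MTV2}.

\begin{theorem}
\label{thm:pointwise}
Let $R \subset \RP^1$ be a finite set containing $\infty$, and suppose
that $x \in X$ has $\wt_a(x) = 0$ for all $a \in \CP^1 \setminus R$.
Then $x$ is real, and $\bigcap_{a \in R} N_a(x) = \{0\}$.
\end{theorem}

The first assertion is the Shapiro-Shapiro conjecture, proved
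in~\cite{EG} for $d=2$ and in~\cite{MTV1} in general. The second amounts
to transversality for arbitrary osculating Schubert conditions. It was
obtained in~\cite{MTV2} by identifying the coordinate ring of a Schubert
intersection with a Bethe algebra of the Gaudin model.
Purbhoo~\cite{Pur} deduced from that result the analogue for $\OGn$
conjectured by Sottile~\cite{Sot}, which is Theorem~\ref{thm:main} below.

Simpler approaches to reality have appeared since, but to our knowledge
transversality for arbitrary partitions has continued to rest on Bethe
algebras. Levinson and Purbhoo found a topological proof of reality, and
remark that full transversality does not seem to follow easily from
it~\cite[\S 6.2]{LP}. The algebraic proof was simplified and strengthened
in~\cite{Pur2, KP}, but the scheme-theoretic statement in~\cite{KP} for
Wronskians with repeated roots uses~\cite{MTV2}.

Here we prove both assertions by showing that an explicit subharmonic
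function is bounded. Section~\ref{sec:OG} then gives the theorem for
$\OGn$, and Section~\ref{sec:more} records two by-products. Beyond linear
algebra and calculus, the proof of Theorem~\ref{thm:main} uses only the
maximum principle and the description of Schubert cells as Borel orbits.

The positivity in Lemma~\ref{lem:subharmonic} has a close precedent.
Dimakis and Wentworth~\cite[\S 3.1]{DW}, extending a rank two theorem of
Faltings~\cite{Fal}, use the same rank one trace identity, and a similar
treatment of the equality case, for first order deformations of opers
with real monodromy on a compact surface. What we add is the bound at
ramification points, and the observation that the identity also
compares $x$ directly with its complex conjugate.

\medskip

For a column $f = (f_1, \dots, f_d)^T$ of holomorphic functions, let
$$M_f := \big(f,\ f',\ \dots,\ f^{(d-1)}\big)$$
be its $d \times d$ Wronskian matrix. A bar over a matrix-valued function
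conjugates the value of each entry, \emph{without transposing}.

\begin{lemma}
\label{lem:subharmonic}
Let $f, g : \Omega \to \CC^d$ be holomorphic on a connected open set
$\Omega \subset \CC$, with $M_f$ invertible throughout $\Omega$, and put
$G = M_g M_f^{-1}$. Then $\tr(G\overline G)$ is real and subharmonic. If
it is harmonic, then $G$ is constant, so each $g_i$ is in the linear span
of $f_1, \dots, f_d$.
\end{lemma}

\begin{proof}
The trace is real because $\tr(G \overline G) = \tr(\overline G G)$.
We have $Gf^{(j)} = g^{(j)}$ for $0 \leq j \leq d-1$. Differentiating
gives $G'f^{(j)} = 0$ for $0 \leq j \leq d-2$. Hence $G' = pq$, where $p$
is the column $G'f^{(d-1)}$ and $q$ is the last row of $M_f^{-1}$.
Therefore
$$\partial_z \partial_{\bar z} \tr(G\overline G)
= \tr(p\,q\,\overline p\,\overline q)
= (q\overline p)(\overline q p) = |q \overline p|^2 \geq 0\,.$$

Suppose that $q\overline p$ vanishes identically. Write
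$\overline p = \sum_{j=0}^{d-1} c_j f^{(j)}$, with smooth coefficients
$c_j$. Then $c_{d-1} = q \overline p = 0$. Since
$\partial_z \overline p = 0$, differentiating this expansion and
comparing coefficients yields $c_{j-1} = -\partial_z c_j$ for
$1 \leq j \leq d-1$. Thus all $c_j$ vanish, so $p = 0$ and $G' = 0$.
The last claim follows from $g = Gf$.
\end{proof}

Part (i) of the next lemma is the classical Pl\"ucker formula
(see~\cite{EH}). One computation gives both parts.

\begin{lemma}
\label{lem:local}
Let $f = (f_1, \dots, f_d)^T$ be a basis of $x \in X$.
\begin{enumerate}
\item[(i)] For $a \in \CC$, the polynomial $\det M_f$ vanishes to order
exactly $\wt_a(x)$ at $z=-a$. Moreover
$\sum_{a \in \CP^1} \wt_a(x) = d(m-d)$.
\item[(ii)] Suppose that $f$ is adapted to $a \in \CP^1$, and that
$g \in E^d$ satisfies $\ord_a g_i \geq \ord_a f_i$ for all $i$. If
$G = M_gM_f^{-1}$, then $\tr(G\overline G)$ and $\tr(G^2)$ are bounded as
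$z \to -a$.
\end{enumerate}
\end{lemma}

\begin{proof}
A change of basis only rescales $\det M_f$, so in both parts we may take
$f$ adapted to $a$, with orders $e_i$. Put
$$(w,k_i) := \begin{cases}
(z+a,\ e_i) & \text{if } a \in \CC\,, \\
(z,\ m-1-e_i) & \text{if } a = \infty\,.
\end{cases}$$
For $g$ as in (ii), let $b_i$ be the coefficient of $w^{k_i}$ in $g_i$.
As $z \to -a$,
$$w^{j-k_i} g_i^{(j)} \ \longrightarrow\
b_i\, k_i(k_i-1) \dotsm (k_i-j+1)\,.$$
Thus, with $D = \diag(w^{k_1}, \dots, w^{k_d})$, we have
$$M_g = D\,A_g\,\diag(1, w^{-1}, \dots, w^{1-d})\,,$$
where the matrix $A_g$ has a finite limit. For $g=f$, the determinant of
this limit is $\prod_i b_i \prod_{i<j}(k_j-k_i) \neq 0$, by Vandermonde's
formula.

It follows that $\det M_f$ is asymptotic to a nonzero multiple of
$w^{\sum k_i - \binom d2}$. The exponent is $\wt_a(x)$ if $a \in \CC$,
and $d(m-d) - \wt_\infty(x)$ if $a = \infty$. Equating the number of
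roots of $\det M_f$ with its degree proves (i).

For (ii), we have $G = D(A_gA_f^{-1})D^{-1}$ with $A_gA_f^{-1}$ bounded,
so $G_{ij} = O(|w|^{k_i-k_j})$. Hence $\sum_{i,j} |G_{ij}|\,|G_{ji}|$ is
bounded, and this sum dominates the absolute values of both traces.
\end{proof}

We also need a standard form of Liouville's theorem.

\begin{lemma}
\label{lem:liouville}
On a compact connected Riemann surface with finitely many points removed,
every bounded smooth subharmonic function $u$ is constant.
\end{lemma}

\begin{proof}
Take disjoint coordinate discs $|t| \leq 1$ centred at the punctures. On
each, the maximum principle bounds $u + \varepsilon \log|t|$, for
$\varepsilon > 0$, by the maximum of $u$ on $|t|=1$. Letting
$\varepsilon \to 0$, we see that $u$ attains its supremum on the compact
complement of the open discs. So $u$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
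Let $\Omega = \CP^1 \setminus \{-a \mid a \in R\} \subset \CC$. By
Lemma~\ref{lem:local}(i), $M_f$ is invertible on $\Omega$ for every basis
$f$ of $x$. Write $p^*(z) := \overline{p(\bar z)}$ for the polynomial
obtained by conjugating the coefficients of $p$.

\smallskip
\emph{Reality.}
Choose a basis $f$ of $x$, and define on $\Omega$
$$G := M_{f^*}M_f^{-1}\,, \qquad u := \tr(G\overline G)\,.$$
Replacing $f$ by $Bf$, with $B \in \mathrm{GL}_d(\CC)$, replaces $G$ by
$\overline B G B^{-1}$, and $G\overline G$ by
$\overline B (G \overline G) \overline B^{-1}$. So $u$ does not depend on
the basis, and to study it near $-a$, for $a \in R$, we may take $f$
adapted to $a$. Because $a$ is real, $\ord_a f_i^* = \ord_a f_i$, and
Lemma~\ref{lem:local}(ii) shows that $u$ is bounded near $-a$. Hence $u$
is bounded on $\Omega$. It is subharmonic by
Lemma~\ref{lem:subharmonic}, so constant by Lemma~\ref{lem:liouville}.
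Now Lemma~\ref{lem:subharmonic} gives $f_i^* \in x$ for all $i$. Thus $x$
is stable under conjugation, that is, real.

\smallskip
\emph{Transversality.}
Since $x$ and the points of $R$ are real, $\bigcap_{a \in R} N_a(x)$ is
stable under conjugation. It is therefore enough to show that every real
element $v$ of this space is zero. Choose a real basis $f$ of $x$ and a
real lift $\theta : x \to E$ of $v$, and define on $\Omega$
$$G := M_{\theta f}M_f^{-1}\,, \qquad
u := \tr(G\overline G) - \re \tr(G^2) = 2\tr\big((\im G)^2\big)\,,$$
where $\theta$ and $\im$ are applied entry by entry. Another real basis
conjugates $G$ by a constant real matrix, and another real lift adds a
constant real matrix to $G$. So $u$ depends on neither choice.

Given $a \in R$, take a real basis adapted to $a$, and a lift of $v$ that
does not decrease $\ord_a$. Averaging this lift with its conjugate, we
may assume it is real. By Lemma~\ref{lem:local}(ii), $u$ is bounded near
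$-a$. As $\re\tr(G^2)$ is harmonic, $u$ is again a bounded subharmonic
function on $\Omega$, hence constant. Therefore $\tr(G \overline G)$ is
harmonic, and Lemma~\ref{lem:subharmonic} gives $\theta(x) \subset x$.
This means that $v=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The theorem for $\OGn$}
\label{sec:OG}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Now take $d=n$ and $m = 2n+1$. For $p, q \in E = \CC_{2n}[z]$, set
$$\langle p,q \rangle := \sum_{k=0}^{2n} (-1)^k p^{(k)}(z)\,q^{(2n-k)}(z)\,.$$
The derivative of this sum telescopes to zero, so the sum is a constant.
Evaluating at $z=0$ identifies it with the non-degenerate symmetric form
of~\cite{Pur}. If $\ord_a p + \ord_a q > 2n$, every term vanishes at
$z=-a$ (identically, if $a = \infty$). Hence
$F_i(a)^\perp = F_{2n+1-i}(a)$, and the osculating flags are orthogonal.

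Let $Y \subset X$ be the variety of $n$-dimensional isotropic subspaces
of $E$. It is smooth and projective, of dimension $n(n+1)/2$. Let
$\Sigma$ be the set of strict partitions with parts at most $n$, and write
$|\sigma|$ for the sum of the parts of $\sigma \in \Sigma$. List the parts
of $\sigma$, together with the negatives of the remaining elements of
$\{1, \dots, n\}$, as $\hat\sigma^1 > \dots > \hat\sigma^n$. The
associated \bfdef{Schubert variety} is
$$Y_\sigma(a) := \big\{y \in Y \ \big|\
\dim\big(y \cap F_{n+1-\hat\sigma^i}(a)\big) \geq i
\text{ for } 1 \leq i \leq n\big\}\,.$$
In terms of the orders of $y$ at $a$, these conditions read
\begin{equation}
\label{eq:orders}
e_i \geq n + \hat\sigma^i\,, \qquad 1 \leq i \leq n\,.
\end{equation}
The \bfdef{Schubert cell} $Y^\circ_\sigma(a)$ is the locus where they are
all equalities. As for any orthogonal flag, the cell is open in
$Y_\sigma(a)$, has codimension $|\sigma|$ in $Y$, and is an orbit of the
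stabilizer of $F_\bullet(a)$ in $\mathrm{SO}(E)$; see~\cite{FP}.

\begin{theorem}[Purbhoo~\cite{Pur}]
\label{thm:main}
Let $\sigma_1, \dots, \sigma_s \in \Sigma$ satisfy
$\sum_j |\sigma_j| = \dim Y$. For any distinct points
$a_1, \dots, a_s \in \RP^1$, the intersection
$$Y_{\sigma_1}(a_1) \cap \dots \cap Y_{\sigma_s}(a_s)$$
is finite and transverse, and all of its points are real.
\end{theorem}

\begin{proof}
Adding the vacuous condition $Y_\emptyset(\infty) = Y$ if necessary, we
may assume that $R = \{a_1, \dots, a_s\}$ contains $\infty$.

Since $\sum_i \hat\sigma^i = 2|\sigma| - \binom{n+1}2$,
summing~\eqref{eq:orders} shows that $\wt_a(y) \geq 2|\sigma|$ for
$y \in Y_\sigma(a)$, with equality only on the cell. For a point $y$ of
the intersection, Lemma~\ref{lem:local}(i) therefore gives
$$n(n+1) = \sum_{a \in \CP^1} \wt_a(y) \geq \sum_{j=1}^s \wt_{a_j}(y)
\geq 2\sum_{j=1}^s |\sigma_j| = n(n+1)\,.$$
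(This is the dimension count of~\cite{Pur}.) So $y$ has weight zero
outside $R$, and lies in each cell $Y^\circ_{\sigma_j}(a_j)$. By
Theorem~\ref{thm:pointwise}, $y$ is real.

Because the cell is an open orbit, $Y_{\sigma_j}(a_j)$ is smooth at $y$,
and each of its tangent vectors there is induced by an endomorphism of
$E$ preserving $F_\bullet(a_j)$. Thus
$T_yY_{\sigma_j}(a_j) \subset N_{a_j}(y)$. By
Theorem~\ref{thm:pointwise}, the natural map
$$T_yY \longrightarrow \bigoplus_{j=1}^s T_yY \big/ T_yY_{\sigma_j}(a_j)$$
is injective. Both sides have dimension $\dim Y$, so it is an
isomorphism, and the intersection is transverse at $y$. In particular
every point of the intersection is isolated, and by compactness there are
finitely many.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Consequences}
\label{sec:more}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

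Return to arbitrary $d$ and $m$. The Schubert variety
$X_\lambda(a) \subset X$ of a partition
$\lambda = (\lambda^1 \geq \dots \geq \lambda^d)$, $\lambda^1 \leq m-d$,
is given by $e_i \geq \lambda^i + d - i$. On it $\wt_a \geq |\lambda|$,
with equality exactly on the Schubert cell, an orbit of the stabilizer of
$F_\bullet(a)$ in $\mathrm{GL}(E)$. The proof of Theorem~\ref{thm:main}
then applies with $|\lambda|$ in place of $2|\sigma|$, and recovers the
usual form of the Mukhin-Tarasov-Varchenko theorem: for distinct
$a_j \in \RP^1$ and $\sum_j |\lambda_j| = d(m-d)$, the intersection
$\bigcap_j X_{\lambda_j}(a_j)$ is finite, transverse and real.

The reality argument also works in higher genus. Let $C$ be a compact
connected Riemann surface with an antiholomorphic involution $\tau$, and
let $\Psi : C \to \CP^{d-1}$ be a holomorphic map whose image lies in no
hyperplane. The \bfdef{ramification points} of $\Psi$ are the zeros of
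$\det M_f$, where $f$ is a local lift of $\Psi$ to
$\CC^d \setminus \{0\}$, written in a local coordinate. They form a
finite set. Put $\Psi^* := \overline{\Psi \circ \tau}$.

\begin{theorem}
\label{thm:genus}
If $\tau$ fixes every ramification point of $\Psi$, then
$\Psi^* = A \circ \Psi$ for some $A \in \mathrm{PGL}_d(\CC)$.
\end{theorem}

\begin{proof}
The maps $\Psi$ and $\Psi^*$ have the same set $R$ of ramification
points. Near a point of $C \setminus R$, choose a coordinate and lifts
$f$, $g$ of $\Psi$, $\Psi^*$. Since
$\det M_{\varphi g} = \varphi^d \det M_g$ for a scalar function
$\varphi$, we can arrange that $\det M_g = \det M_f$. Changing the
coordinate, or multiplying $f$ and $g$ by a common nonvanishing function,
multiplies $M_f$ and $M_g$ on the right by the same invertible matrix.
So $G = M_gM_f^{-1}$ is determined up to a $d$th root of unity, and
$u = \tr(G\overline G)$ is a well defined function on $C \setminus R$. It
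is subharmonic by Lemma~\ref{lem:subharmonic}.

At a point of $R$, choose a centred coordinate $z$ in which $\tau$ is
$z \mapsto \bar z$, and a lift $f$ of $\Psi$. Then
$f^*(z) = \overline{f(\bar z)}$ lifts $\Psi^*$, and
$\det M_f/\det M_{f^*}$ is holomorphic and nonzero at $0$. We may
therefore take $g = \varphi f^*$, where $\varphi$ is a holomorphic $d$th
root of this ratio. Replacing $(f,g)$ by $(Bf, \overline B g)$, with
$B \in \mathrm{GL}_d(\CC)$, leaves $\tr(G \overline G)$ unchanged, so we
may assume that the $f_i$ vanish to distinct orders at $0$. Each $g_i$
vanishes to the same order as $f_i$. The proof of
Lemma~\ref{lem:local}(ii) for $a=0$ applies unchanged to convergent power
series, and shows that $u$ is bounded near $0$.

By Lemma~\ref{lem:liouville}, $u$ is constant. By
Lemma~\ref{lem:subharmonic}, a local branch of $G$ is then a constant
invertible matrix $A$. So $\Psi^* = A \circ \Psi$ on an open set, and
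hence on $C$.
\end{proof}

For $d=2$, Theorem~\ref{thm:genus} says that a meromorphic function on a
real curve with only real critical points agrees with its conjugate up to
a M\"obius transformation. This answers the total reality question of
Ekedahl, Shapiro and Shapiro~\cite{ESS}. The previously known cases are
described in~\cite{Sha}.

\begin{thebibliography}{MTV2}

\bibitem[DW]{DW}
P.~Dimakis and R.~Wentworth,
\emph{Discreteness of real $\mathrm{SL}_n$-opers},
arXiv:2610.07453.

\bibitem[EH]{EH}
D.~Eisenbud and J.~Harris,
\emph{Divisors on general curves and cuspidal rational curves},
Invent. Math. \textbf{74} (1983), 371--418.

\bibitem[ESS]{ESS}
T.~Ekedahl, B.~Shapiro and M.~Shapiro,
\emph{First steps towards total reality of meromorphic functions},
Mosc. Math. J. \textbf{6} (2006), 95--106.

\bibitem[EG]{EG}
A.~Eremenko and A.~Gabrielov,
\emph{Rational functions with real critical points and the B. and M.
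Shapiro conjecture in real enumerative geometry},
Ann. of Math. \textbf{155} (2002), 105--129.

\bibitem[Fal]{Fal}
G.~Faltings,
\emph{Real projective structures on Riemann surfaces},
Compositio Math. \textbf{48} (1983), 223--269.

\bibitem[FP]{FP}
W.~Fulton and P.~Pragacz,
\emph{Schubert varieties and degeneracy loci},
Lecture Notes in Math. 1689, Springer, 1998.

\bibitem[KP]{KP}
S.~N.~Karp and K.~Purbhoo,
\emph{Universal Pl\"ucker coordinates for the Wronski map and positivity
in real Schubert calculus},
arXiv:2309.04645.

\bibitem[LP]{LP}
J.~Levinson and K.~Purbhoo,
\emph{A topological proof of the Shapiro-Shapiro conjecture},
Invent. Math. \textbf{226} (2021), 521--578; arXiv:1907.11924.

\bibitem[MTV1]{MTV1}
E.~Mukhin, V.~Tarasov and A.~Varchenko,
\emph{The B. and M. Shapiro conjecture in real algebraic geometry and the
Bethe ansatz},
Ann. of Math. \textbf{170} (2009), 863--881.

\bibitem[MTV2]{MTV2}
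E.~Mukhin, V.~Tarasov and A.~Varchenko,
\emph{Schubert calculus and representations of the general linear group},
J. Amer. Math. Soc. \textbf{22} (2009), 909--940.

\bibitem[Pur1]{Pur}
K.~Purbhoo,
\emph{Reality and transversality for Schubert calculus in $\OGn$},
arXiv:0911.2039.

\bibitem[Pur2]{Pur2}
K.~Purbhoo,
\emph{An identity in the Bethe subalgebra of $\CC[\mathfrak{S}_n]$},
Proc. Lond. Math. Soc. \textbf{127} (2023).

\bibitem[Sha]{Sha}
B.~Shapiro,
\emph{Total reality of meromorphic functions in positive genus},
arXiv:2612.44853.

\bibitem[Sot]{Sot}
F.~Sottile,
\emph{Frontiers of reality in Schubert calculus},
Bull. Amer. Math. Soc. \textbf{47} (2010), 31--71; arXiv:0907.1847.

\end{thebibliography}

\end{document}
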